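\documentclass[12pt]{amsart}
\usepackage{amsfonts}
\usepackage{amssymb}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\CCC}{\mathcal{C}}
\newcommand{\sd}{\mathbin{\triangle}}

\DeclareMathOperator{\NE}{NE}
\DeclareMathOperator{\Hdim}{Hdim}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\adj}{adj}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Dimension dichotomy for torus covers]
{Dimension dichotomy for nonergodic directions on all branched covers of tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{37E35, 32G15, 37A05, 11K55}
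\keywords{Translation surfaces, unique ergodicity, Hausdorff dimension, skew products}

\begin{abstract}
On every finite branched cover of a flat torus, the set of minimal but not uniquely ergodic directions has Hausdorff dimension $0$ or $1/2$. The genus, the number of branch points and the monodromy are arbitrary. The dimension is $1/2$ as soon as one irrational direction that is not Liouville fails to be ergodic. If the branch points are algebraic, it is $1/2$ unless the surface is strictly ergodic. The same holds for directions with at least $s$ ergodic measures, and for finite group extensions of rotations by step functions.
\end{abstract}
\maketitle

\section{Introduction and Statement of Theorems}

A translation surface $X$ carries a straight line flow in each direction, and outside a countable set of directions this flow is minimal. Write $\NE(X)$ for the set of directions in which it is minimal but not uniquely ergodic. The surface is \emph{strictly ergodic} if $\NE(X)$ is empty, as happens for lattice surfaces (\cite{Ve3}). The set $\NE(X)$ always has measure zero (\cite{KMS}), and Masur (\cite{Ma}) proved that its Hausdorff dimension is at most $1/2$.

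The first nonergodic minimal directions were found by Veech (\cite{Ve1}), on double covers of a torus with two branch points. Cheung, Hubert and Masur (\cite{CHM1}) showed that $\NE(X)$ is uncountable for double covers of lattice surfaces branched over a singularity and an aperiodic point. This raises the question of how large $\NE(X)$ is when strict ergodicity fails.

For typical surfaces the dimension is positive (\cite{MaSm}), and it has been shown to equal $1/2$ in many cases (\cite{AtCh,ChaMa,We}). Wei and Yang (\cite{WeYa}) obtained the value $1/2$ for every non-lattice surface in the non-arithmetic eigenform loci of genus $2$. For covers of tori the answer depends on the arithmetic of the branch points. In Veech's examples the dimension is $1/2$ when the slit is Diophantine and can be $0$ otherwise (\cite{Ch} and its appendix by Boshernitzan). Cheung, Hubert and Masur (\cite{CHM2}) then proved that for double covers with two branch points no other value occurs. Extensions to some further families of slit tori have been studied by Y.~Huang, and criteria for unique ergodicity of covers and skew products are given in \cite{FeHu,BaSh}. These results leave open whether more branch points, or more complicated monodromy, can produce a value between $0$ and $1/2$.

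We show that they cannot. Slopes are measured in a basis of the period lattice of the torus.

\begin{thm}\label{thm:main}
Let $X$ be any finite branched cover of a flat torus. Then $\Hdim\NE(X)$ is either $0$ or $1/2$. It is $1/2$ if and only if area fails to be ergodic in some direction whose slope is irrational and not Liouville.
\end{thm}

The direction in the second statement need not be minimal. For instance, one system of parallel saddle connections that disconnects $X$ is enough, if its slope is irrational and not Liouville. For algebraic branch points no condition on the slope is needed beyond irrationality.

\begin{thm}\label{thm:algebraic}
Let $X$ be a finite cover of $\R^2/\Z^2$ whose branch points have algebraic coordinates. Then either every irrational direction is uniquely ergodic, or $\Hdim\NE(X)=1/2$.
\end{thm}

Both theorems apply to the finite group extensions of rotations considered by Veech in \cite{Ve1,Ve2}.

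\begin{coro}\label{cor:skew}
Let $\Gamma$ be a finite group and $f:\R/\Z\to\Gamma$ a step function. The set of $\alpha$ for which $(x,\gamma)\mapsto(x+\alpha,\gamma f(x))$ is minimal but not uniquely ergodic has Hausdorff dimension $0$ or $1/2$. If the discontinuities of $f$ are algebraic, this set is empty or has dimension $1/2$.
\end{coro}

Indeed, cut $\Gamma\times\R^2/\Z^2$ along a horizontal circle and reglue the sheets according to $f$. The skew product is a return map of the flow in direction $(\alpha,1)$ on the resulting cover. If the cover is disconnected, the skew product is never minimal.

Theorem~\ref{thm:main} is the case $s=2$ of a more precise statement. Let $\NE_s(X)$ be the set of minimal directions with at least $s$ ergodic probability measures. Say that a direction \emph{has $s$ pieces} if its flow has $s$ disjoint invariant sets of positive area. Tame splitting sequences are defined in \S\ref{ss:split}.

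\begin{thm}\label{thm:general}
For a finite branched cover $X$ of a flat torus and $s\ge2$, the following are equivalent.
\begin{enumerate}
\item $\Hdim\NE_s(X)>0$.
\item Some direction of irrational, non-Liouville slope has $s$ pieces.
\item $X$ has a tame splitting sequence of order $s$.
\item $\Hdim\NE_s(X)=1/2$.
\end{enumerate}
\end{thm}

Theorem~\ref{thm:algebraic} is also proved for every $s$. We do not decide whether intermediate dimensions occur on surfaces that do not cover a torus.

The proof in \cite{CHM2} rests on an explicit list of the separating slits, and no such list is available for a general cover. We use one nonergodic direction as a template instead. A theorem of Sonin (\cite{So}) on martingales with finitely many values shows that this direction comes from a sequence of periodic directions with summable area exchange. This is a converse to the criterion of Masur and Smillie (\cite{MaSm}); a converse for slit tori was proved in \cite{CHM2}. Next we pass back and forth a bounded number of times between consecutive periodic directions, applying large Dehn twists that return the cover almost to itself. Trees of directions obtained by twisting go back to \cite{Ch,CHM1}. The choice of twists supplies the dimension, and the area exchange is only multiplied by a constant.

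The main difficulty is that the errors in these returns must be corrected, again with a bounded number of twists. When the branch points are close to rational points, this is a problem in $\SL(2,\Z/q\Z)$, in which every intermediate position of the branch points is constrained. We solve it with six twists, using Kloosterman sums.

\section{Background}

\subsection{Covers}
After a linear change of coordinates the torus is $T=\R^2/\Z^2$. Let $\pi:X\to T$ be a connected cover of degree $d$, and put $N=d!$. Fix $p_1,\dots,p_k\in\R^2$, $k\ge1$, representing distinct points of $T$ that include all branch points. We write $|A|$ for the area of $A\subset X$.

For $w\in\R^2$ let $\phi^w$ be the time one map of the flow with velocity $w$. It is defined almost everywhere and preserves area. A set is \emph{$w$-invariant} if it is invariant under all $\phi^{tw}$. If $w\in\Z^2$ is primitive, then the regular leaves in direction $w$ are closed and $\phi^{Nw}$ is the identity on them.

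In an irrational direction every invariant probability measure projects to Lebesgue measure on $T$, so it is absolutely continuous. Hence a minimal direction lies in $\NE_s(X)$ exactly when it has $s$ pieces.

For $h\in\SL(2,\Z)$ let $X_h$ be the same measure space $X$ with the projection $h^{-1}\circ\pi$. Its marked points are the $h^{-1}p_i$, and direction $w$ on $X_h$ is direction $hw$ on $X$. For primitive $w$, the Dehn twist of $T$ in direction $w$ is
$$\tau_w(v)=v+\det(w,v)\,w.$$

\subsection{Splitting sequences}\label{ss:split}
\begin{definition}
A \emph{splitting sequence of order $s$} consists of primitive vectors $u_j\in\Z^2$, with $u_j$ not parallel to $u_{j+1}$, and $u_j$-invariant measurable sets $B_j^1,\dots,B_j^s\subset X$, such that
$$\sum_j|B_j^l\sd B_{j+1}^l|<\infty\qquad(1\le l\le s),$$
and such that the $s$ limit sets are disjoint and have positive area. It is \emph{tame} if $|u_j|\le\exp(r^j)$ for some $r$ and all $j$.
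\end{definition}

\subsection{Dimension and exponential sums}
Besides Masur's upper bound, we use the following standard facts. The Liouville numbers have Hausdorff dimension $0$.

Suppose a Cantor set is built so that each interval of level $n-1$ contains at least $m_n$ intervals of level $n$, separated by gaps of size at least $\epsilon_n$, with $\epsilon_n$ decreasing. By \cite[Example 4.6]{Fa} its dimension is at least
\begin{equation}\label{eq:falconer}
\liminf_{n\to\infty}\frac{\log(m_1\cdots m_{n-1})}{-\log(m_n\epsilon_n)}.
\end{equation}

Write $\mathrm e(x)=\exp(2\pi ix)$, and let $\sigma_0(q)$ be the number of divisors of $q$, so that $\sigma_0(q)=q^{o(1)}$. The Weil--Estermann bound (\cite{Es}) states that, with $\bar b$ the inverse of $b$ modulo $q$,
\begin{equation}\label{eq:weil}
\Big|\sum_{b\in(\Z/q\Z)^*}\mathrm e\Big(\frac{xb+y\bar b}{q}\Big)\Big|\le\sigma_0(q)\,q^{1/2}\gcd(x,y,q)^{1/2}.
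\end{equation}

\section{Preliminary lemmas}

\subsection{Martingales with few values}
The first lemma is a form of Sonin's theorem on barriers (\cite{So}). We include a proof.

\begin{lemma}\label{lem:barrier}
Let $M_0,M_1,\dots$ be a finite or infinite martingale, and put $V=\sum\EE(M_{n+1}-M_n)^2$. Suppose each $M_n$ takes at most $\nu$ values in a closed interval $I$ of positive length. Then there are $d_n\in I$ with
$$\sum_n\PP\big(\{M_n>d_n\}\sd\{M_{n+1}>d_{n+1}\}\big)\le C\big(V+\PP(M_0\in I)\big),$$
where $C$ depends only on $\nu$ and the length of $I$.
\end{lemma}
\begin{proof}
We use induction on $\nu$, and rescale so that $I=[0,10]$. If $\nu=0$, take $d_n=5$; a crossing then requires a jump of size at least $10$.

Let $\nu\ge1$ and put $m_a=\PP(M_a\in[2,8])$. Divide time into blocks, the first starting at $0$. A block that starts at $a$ ends just before the first $b>a$ with $\EE(M_b-M_a)^2\ge m_a/2$. By orthogonality of increments, the numbers $m_a$ of the completed blocks have sum at most $2V$. A block that is never completed has $m_a\le\PP(M_0\in I)+V$.

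If $m_a=0$, the block is the single time $a$, and we set $d_a=5$. Otherwise $M_a$ lies in $[2,5]$, or in $[5,8]$, with probability at least $m_a/2$. In the first case Chebyshev's inequality shows that each $M_n$ of the block takes a value in $(1,6)$, and so takes at most $\nu-1$ values in $[6,7]$. In the second case it takes at most $\nu-1$ values in $[3,4]$. Choose the $d_n$ of the block in this smaller interval by induction. The crossings inside all blocks then contribute $O(V+\sum m_a)$.

Every $d_n$ lies in $[3,7]$. So a crossing on entering the block that starts at $b$ forces $M_b\in[2,8]$ or $|M_b-M_{b-1}|\ge1$. These crossings also contribute $O(V+\sum m_a)$.
\end{proof}

\subsection{Twisting a cover}
\begin{lemma}\label{lem:twist}
Let $\pi:Y\to T$ be a cover of degree $d$ with marked points $p_i$. Let $w$ be primitive and $b\in N\Z$. Suppose that the real numbers $c_i$ satisfy $c_i\equiv b\det(w,p_i)\pmod N$, and that $c_i=c_{i'}$ whenever $\det(w,p_i-p_{i'})\in\Z$. Let $c$ be the $1$-periodic function that linearly interpolates the values $c(\det(w,p_i))=c_i$, and put
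$$\chi(z)=z-c(\det(w,z))\,w.$$
Then $\tau_w^{-b}\circ\pi=\chi\circ\pi\circ\psi$ for a homeomorphism $\psi$ of $Y$ that maps each closed leaf in direction $w$ to itself.
\end{lemma}
\begin{proof}
The function $g(y)=by-c(y)$ defines a continuous map $\R/\Z\to\R/N\Z$ that vanishes at the heights $\det(w,p_i)$. On closed leaves at height $y$ let $\psi=\phi^{-g(y)w}$. This is well defined because $\phi^{Nw}$ is the identity there. It extends continuously by the identity to the leaves at the heights of the marked points. The formula is immediate.
\end{proof}

Thus the twisted cover is obtained from $Y$ by dragging each $p_i$ to $p_i-c_iw$. Suppose all $|c_i|\le\eta<1/2$; the second hypothesis is then automatic. Let $\Omega\subset T$ have distance greater than $\eta|w|$ from the $p_i$. Follow $\psi$ by the lift of the short segment from $z$ to $\chi(z)$. This gives an isomorphism over $\Omega$ from the twisted cover to $Y$, and it keeps each point on its closed leaf.

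\subsection{Multiples of a point on a torus}
Let $\TT=\R^k/\Z^k$. For integer vectors $m\in\Z^k$ and for real matrices, $|\cdot|$ is the largest absolute value of an entry. The symbol $\|\cdot\|$ is the distance, in this norm, to the nearest integer point. Let $\Lambda\subset\Z^k$ be a primitive sublattice, and let
$$G=\{y\in\TT: m\cdot y=0\text{ for all }m\in\Lambda\}.$$
This is a connected subtorus. Write $\|y\|_G$ for the distance from $y$ to $G$. For a $k\times2$ matrix, $\|\cdot\|_G$ is the maximum over its columns. Put
$$\mu_M(y)=\min\{\|m\cdot y\|: m\in\Z^k\setminus\Lambda,\ |m|\le M\},$$
with the value $1$ if there is no such $m$.

For an integer $H$ consider the kernel
$$F(y)=\prod_{i=1}^k\cos^{2H^3}(\pi y_i).$$
Its Fourier coefficients $\hat F(m)$ are nonnegative, have sum $1$, and vanish for $|m|>H^3$. Also $\hat F(0)\ge(3H^3)^{-k}$, and $F(y)\le e^{-H}$ when $\|y\|\ge1/H$.

\begin{lemma}\label{lem:equi}
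Let $H$ be large in terms of $k$, and let $\zeta,z\in G$ with $\mu_{H^3}(\zeta)>0$. In any interval of at least $H^{4k}/\mu_{H^3}(\zeta)$ integers, the proportion of $a$ with $\|a\zeta-z\|\le1/H$ is at least $H^{-4k}$.
\end{lemma}
\begin{proof}
Average $F(a\zeta-z)$ over the interval. The frequencies in $\Lambda$ contribute at least $\hat F(0)$. Summing geometric series, the others contribute at most $H^{-4k}/2$ in absolute value. The average is at most the stated proportion plus $e^{-H}$.
\end{proof}

The next lemma is a standard estimate of Vinogradov type.

\begin{lemma}\label{lem:vino}
Let $0<\sigma<1$, and let $I$ consist of $A\ge2/\sigma$ consecutive integers. Let $\alpha,\beta\in\R$, and suppose $\|l\alpha\|\ge\lambda>0$ for $1\le l\le2/\sigma$. If $\gamma\le\min(\sigma/8,\sigma^2A\lambda/32)$, then $\|a\alpha+\beta\|\le\gamma$ for at most $\sigma A$ values of $a\in I$.
\end{lemma}
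\begin{proof}
If there are more, two of them differ by some $l\le2/\sigma$, and $\omega=\|l\alpha\|$ lies in $[\lambda,2\gamma]$. Along each residue class modulo $l$, the point $a\alpha+\beta$ moves around the circle in steps of size $\omega$. It passes through the arc $[-\gamma,\gamma]$ at most $A\omega/l+2$ times, each time for at most $4\gamma/\omega$ terms. The total is at most $4\gamma A+8\gamma l/\om\le\sigma A$, a contradiction.
\end{proof}

\subsection{Six twists}
Put
$$U(a)=\begin{pmatrix}1&a\\0&1\end{pmatrix},\qquad V(a)=\begin{pmatrix}1&0\\a&1\end{pmatrix}.$$
Multiplying on the right by either matrix adds a multiple of one column, which we call the \emph{pivot}, to the other. Let $\Gamma_\ell\subset\SL(2,\Z)$ be the group of matrices whose off-diagonal entries are divisible by $\ell$ and whose diagonal entries are $1$ modulo $\ell^2$.

\begin{lemma}\label{lem:six}
Fix $C$, and let $H$ be an integer that is large in terms of $k$ and $C$. Let $\ell\ge1$ and $1\le q\le H^C$ be integers. Let $\xi$ be a real $k\times2$ matrix with $q\,m\xi\in\Z^2$ for all $m\in\Lambda$. Assume that each $m\in\Lambda$ with $|m|\le H^3$ is of one of two kinds:
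\begin{itemize}
\item \emph{major}: $\ell m\xi\in\Z^2$;
\item \emph{minor}: $\ell^2m\xi$ has order at least $H^{80k}$ in $(\Q/\Z)^2$.
\end{itemize}
If $g\in\Gamma_\ell$ and $\|\xi g-\xi\|_G\le1/H$, then there are $a_1,\dots,a_6\in\ell\Z$ with
$$g\,V(a_1)U(a_2)V(a_3)U(a_4)V(a_5)U(a_6)\equiv I\pmod q,$$
such that every partial product $g'$ satisfies $\|\xi g'-\xi\|_G\le2/H$.
\end{lemma}
\begin{proof}
Note that $\|\xi v\|_G$ depends only on $v$ modulo $q$. We choose the first and last twists to put the problem in general position, and then solve for the middle four.

\emph{Step 1: general position.} Let $v_1,v_2$ be the columns of $g$. For integers $x,y$ put
$$v=v_1+\ell xv_2,\qquad v'=e_2+\ell ye_1,$$
$$w=(gV(\ell x))^{-1}U(\ell y)=\begin{pmatrix}1+\ell^2\alpha&\ell\beta\\ \ell\gamma&\delta\end{pmatrix},\qquad \delta=1+\ell^2\delta'.$$
Since $\det w=1$, we have $\delta'=\beta\gamma-\alpha\delta$. By the pigeonhole principle, the pairs $(x,y)$ with
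\begin{equation}\label{eq:bohr}
\|\ell x\,\xi v_2\|_G\le1/H,\qquad\|\ell y\,\xi e_1\|_G\le1/H
\end{equation}
form a periodic set of density at least $H^{-2k}$.

Call $f=c_0+c_1x+c_2y+c_3xy$ \emph{primitive} if its coefficients are coprime integers. The density of zeros of such an $f$ modulo $n$ is at most $\sigma_0(n)/n$. It suffices to check this for $n=p^t$. If $p\nmid c_3$, the congruence has the form $x'y'\equiv c$. If $p\mid c_3$ and one of $c_1,c_2$ is a unit, one variable determines the other. In the remaining case there are no zeros.

Write $[f]$ for the largest divisor of $f$ composed of primes dividing $q$, with $[0]=\infty$. Put $Q=H^{10k+4}$. If $[f]>Q$, then $f$ is divisible by some $n\in(Q,Qq]$ composed of such primes. So the density of pairs with $[f]>Q$ is at most
$$Q^{-1/2}\sum_n\sigma_0(n)n^{-1/2}\le Q^{-1/2}\prod_{p\mid q}(1-p^{-1/2})^{-2}\le H^{-5k-1}.$$

We apply this to $O(H^{3k})$ polynomials. If the first row of $g^{-1}$ is $(\alpha_0,\ell\beta_0)$, then the coefficients of $xy$ and $x$ in $\delta'$ are $-\alpha_0$ and $-\beta_0$, which are coprime. Thus $\delta'$ is primitive, and so is $\delta=1+\ell^2\delta'$. For minor $m$, the elements $\ell m\xi v_1$ and $\ell^2m\xi v_2$ generate a subgroup of $\Q/\Z$ of some order $n\ge H^{80k}$ dividing $q$. So $\ell m\xi v\equiv f(x)/n$ with $f$ linear and primitive. The same holds for $\ell m\xi v'$ as a function of $y$.

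The exceptional pairs have density $O(H^{-2k-1})$. We can therefore fix $(x,y)$ satisfying \eqref{eq:bohr}, with $[\delta],[\delta']\le Q$, and such that $\ell m\xi v$ and $\ell m\xi v'$ have order at least $H^{80k}/Q$ for all minor $m$.

\emph{Step 2: the middle twists.} Let $t$ run over the residues modulo $q$ for which $b=\gamma-\delta t$ is prime to $q$. Since $\gcd(\gamma,\delta)=1$, their number $n_*$ is at least $\varphi(q)$. Define $a$ modulo $q$ by $ab\equiv\alpha-\beta t$. Then $U(-\ell a)\,w\,V(-\ell t)$ has upper left entry $1$ modulo $q$, and hence
$$w\equiv U(\ell a)V(\ell b)U(\ell c)V(\ell t)\pmod q,\qquad c=\beta-a\delta.$$
So the twists with parameters $\ell x,\ell a,\ell b,\ell c,\ell t,-\ell y$ take $g$ to the identity modulo $q$. The new columns that they produce are, modulo $q$ and in order,
$$v,\quad v_2+\ell av,\quad e_1-\ell tv',\quad v',\quad e_1,\quad e_2.$$
It remains to find $t$ with $\|\ell a\,\xi v\|_G\le1/H$ and $\|\ell t\,\xi v'\|_G\le1/H$.

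\emph{Step 3: Kloosterman sums.} Let $\bar F(y)=\sum_{m\in\Lambda}\hat F(m)\mathrm e(m\cdot y)$ be the average of $F$ over $y+G$. Then $0\le\bar F\le1$, and $\bar F(y)\le e^{-H}$ when $\|y\|_G\ge1/H$. We have
$$\sum_t\bar F(\ell a\,\xi v)\bar F(\ell t\,\xi v')=\sum_{m,m'\in\Lambda}\hat F(m)\hat F(m')\,S(m,m'),$$
$$S(m,m')=\sum_t\mathrm e\Big(\frac{\lambda a+\lambda't}{q}\Big),\qquad \frac\lambda q=\ell m\xi v,\quad\frac{\lambda'}q=\ell m'\xi v'.$$
If $m$ and $m'$ are both major, then $S=n_*$. These terms contribute at least $n_*(3H^3)^{-2k}$.

For the other terms write $\delta=D\delta_0$ with $D=[\delta]\le Q$. As $t$ varies, $b$ runs once over the units modulo $Dq$ that are congruent to $\gamma$ modulo $D$. Moreover
$$\delta t=\gamma-b,\qquad\delta a\equiv\beta-\delta'\bar b\pmod{Dq}.$$
Up to a constant factor of modulus one, the summand is therefore $\mathrm e\big(-\bar\delta_0(\lambda'b+\lambda\delta'\bar b)/Dq\big)$. Detect the congruence modulo $D$ by additive characters and apply \eqref{eq:weil}. This gives
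$$|S|\le\sigma_0(Dq)\,D\,\big(q\gcd(\lambda',\lambda\delta',q)\big)^{1/2}.$$
One of $m,m'$ is minor, so by Step 1 the greatest common divisor is at most $qQ^2H^{-80k}$. Thus
$$|S|\le\sigma_0(Dq)\,q\,Q^2H^{-40k}\le n_*H^{-11k}.$$
The whole sum consequently exceeds $n_*e^{-H}$. Some term exceeds $e^{-H}$, and the corresponding $t$ is as required.
\end{proof}

\section{Proof of Theorem~\ref{thm:general}}

The implication (4)$\Rightarrow$(1) is trivial. We have (1)$\Rightarrow$(2) because the Liouville numbers have dimension $0$ and rational directions are not minimal. We prove (2)$\Rightarrow$(3) in \S\ref{ss:template}, and (3)$\Rightarrow$(4) in the three subsections after it.

\subsection{From one direction to a splitting sequence}\label{ss:template}
Let $\alpha$ be irrational. Let $v_n\in\Z^2$ be the primitive vectors given by its convergents, and let $q_n$ be their denominators. Thus $v_n-q_n(\alpha,1)$ is horizontal and has length at most $1/q_{n+1}$.

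\begin{lemma}\label{lem:towers}
Let $A\subset X$ be invariant in direction $(\alpha,1)$. There are sets $A_n$ with $|A_n\sd A|\to0$ and $\sum|A_n\sd A_{n+1}|<\infty$ that have the following property. For all indices $n,m,n'$ and all integers $L\ge1$, there is a $v_m$-invariant set $B$ with
\begin{equation}\label{eq:approx}
|B\sd A_n|\le C\Big(\frac{q_n}{q_{m+1}}+\frac{q_m}{q_{n'}}+L\,|A_n\sd A_{n'}|+\frac{q_m}{Lq_{m+1}}\Big).
\end{equation}
Here $C$ depends only on $d$ and $k$.
\end{lemma}
\begin{proof}
Choose a horizontal circle in $T$ that misses the $p_i$, and a base point on it. Let $I_n$ be the short arc from the base point to its $q_n$th return. It is classical that $T$ is the union of two towers, swept out by $I_{n-1}$ in time $q_n$ and by $I_n$ in time $q_{n-1}$. The partitions into their floors of height one become finer as $n$ grows.

Cut these towers from bottom to top along the leaves through the $p_i$, and lift the pieces to $X$. We obtain at most $d(k+2)$ towers of level $n$. Their sides have total height $O(q_n)$, and their bases have total length $O(1/q_n)$. Their floors again form an increasing sequence of partitions, with widths tending to $0$.

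Let $f_n$ be the conditional expectation of $1_A$ with respect to the floors of level $n$. Since $A$ is invariant, $f_n$ is constant on each tower and $f_n\to1_A$ almost everywhere. Lemma~\ref{lem:barrier} gives $d_n\in[\frac13,\frac23]$ such that the sets $A_n=\{f_n>d_n\}$ have the first two properties.

Put $\Delta(w)=|A_n\sd\phi^wA_n|$. Since $A_n$ and $A_{n'}$ are unions of towers,
$$\Delta\big((x,0)\big)\le C|x|q_n,\qquad\Delta\big(t(\alpha,1)\big)\le2|A_n\sd A_{n'}|+C|t|/q_{n'}.$$
The maps $\phi^{w+w'}$ and $\phi^w\phi^{w'}$ agree at a point unless the triangle between the two paths contains a marked point. This happens on a set of area at most $dk|\det(w,w')|$.

For $0\le t\le N$ we have $\Delta(tv_m)\le L\,\Delta(tv_m/L)$. Decompose $tv_m/L$ along $(\alpha,1)$ and $(1,0)$. The estimates above then bound $\Delta(tv_m)$ by the right side of \eqref{eq:approx}. The function
$$\bar f=\frac1N\int_0^N1_{A_n}\circ\phi^{tv_m}\,dt$$
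is $v_m$-invariant, and $\|\bar f-1_{A_n}\|_{L^1}$ obeys the same bound. Take $B=\{\bar f>1/2\}$.
\end{proof}

Now assume (2), with direction $(\alpha,1)$ and disjoint invariant sets $A^1,\dots,A^s$. Apply Lemma~\ref{lem:towers} to each of them, and put $\kappa_n=\sum_l|A_n^l\sd A_{n+1}^l|$. Choose $r_0\ge2$ with $q_{n+1}\le q_n^{r_0}$ for large $n$, and let
$$J_j=\{n: r_0^{2j}\le\log q_n<r_0^{2j+2}\}.$$
For large $j$ this set is nonempty, and its first element satisfies $\log q_n\le r_0^{2j+1}$. There are two cases.

The first case is that $q_{m+1}\ge j^2q_m$ for some $m\in J_j$. Take $n=m$, $n'=m+1$ and $L=1$. The bound in \eqref{eq:approx} is $O(\kappa_m+j^{-2})$.

The second case is that there is no such $m$. Then $J_j$ has at least $j^6$ elements when $j$ is large. As $\sum\kappa_n<\infty$, it contains an interval $[m-2j,m+2j]$ on which the $\kappa_n$ have sum at most $j^{-4}$. Take $n=m-2j$, $n'=m+2j$ and $L=j^2$. Since $q_{i+2}\ge2q_i$, the bound in \eqref{eq:approx} is $O(j^{-2})$.

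In both cases let $u_j=v_m$, and let $B_j^l$ be the sets given by the lemma. The errors $|B_j^l\sd A_n^l|$ are summable in $j$, and the chosen indices $n$ increase with $j$. Hence $\sum_j|B_j^l\sd B_{j+1}^l|<\infty$ and $B_j^l\to A^l$. Finally $\log|u_j|=O(r_0^{2j})$. After reindexing, this is a tame splitting sequence, which proves (3).

\subsection{A tree of twists}
Fix a tame splitting sequence, with $r\ge2$ an integer. Fix $0<\epsilon<1$ and put
$$R_n=\exp\big((1+\epsilon)^n\big).$$
The construction proceeds in steps $n$, grouped into stages $j\ge j_0$. Stage $j$ consists of the steps $n_j\le n<n_{j+1}$, and has an odd number of them. In this stage we set $w_n=u_j$ if $n-n_j$ is even, and $w_n=u_{j+1}$ otherwise. Thus $w_n$ is never parallel to $w_{n+1}$. At step $n$ we choose an integer $b_n$ and put
$$h_n=h_{n-1}\tau_{w_n}^{b_n},$$
starting from the identity.

Every $o(1)$ below tends to $0$ as $n\to\infty$, uniformly in the choices. By taking $j_0$ large we make it small from the first step on.

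\begin{prop}\label{prop:tree}
For every large $j_0$ there are stages of bounded length, numbers $\eta_n>0$, and a tree of admissible sequences $(b_n)$ with the following properties.
\begin{enumerate}
\item[(a)] $b_n\in N\Z$, and each $b_n\det(w_n,h_{n-1}^{-1}p_i)$ is within $\eta_n$ of $N\Z$.
\item[(b)] Both $h_{n-1}^{-1}p_i$ and $h_n^{-1}p_i$ are within $\eta_n$ of $p_i$ in $T$.
\item[(c)] $\sum\eta_n|w_n|^2$ is finite, and tends to $0$ as $j_0\to\infty$.
\item[(d)] $|w_n|=R_n^{o(1)}$ and $|b_n|=R_n^{1+o(1)}$. After any admissible choices at the earlier steps, there are $R_n^{1+o(1)}$ admissible values of $b_n$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\rho=2r$ and $\delta_j=2^{-\rho^j}$. Choose an even integer $K$ with
$$(1+\epsilon)^{K-7}\ge\max(2\rho,5/\epsilon).$$
We take $n_{j_0}=Kj_0$. Each stage will have between $K$ and $K_1=(k+1)K+7$ steps. Consequently, during stage $j$,
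$$|u_j|,|u_{j+1}|,|u_{j+2}|\le\delta_j^{-o(1)},\qquad\delta_j^{-1}=R_n^{o(1)}.$$

\emph{Step 1: coordinates.} Let $P_j$ be the matrix with columns $u_j,u_{j+1}$, and let $D_j=\det P_j$. Let $\Theta$ be the $k\times2$ matrix with $\Theta v=(\det(v,p_i))_i$. In stage $j$ we describe the current matrix $h$ by $g$, where
$$g=P_j^{-1}hP_j,\qquad\xi=\xi_j=\frac{\Theta P_j}{ND_j}.$$
Replacing $g$ by $gU(a)$ multiplies $h$ on the right by $\tau_{u_j}^{a/D_j}$. Replacing $g$ by $gV(a)$ multiplies it by $\tau_{u_{j+1}}^{-a/D_j}$. So a stage is an alternating product $U,V,\dots,V,U$. We always take $|a|\le R_n$. Hence the matrix $g$ before step $n$ satisfies
\begin{equation}\label{eq:norm}
|g|\le R_n^{2/\epsilon}.
\end{equation}

\emph{Step 2: a rational model.} We separate the integer relations that $\xi$ satisfies very accurately from those that it clearly violates. This is a familiar device in quantitative equidistribution; compare \cite{GrTa}. Let
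$$E=\max\big(3\rho,(8k+10)(k+3)^{K_1}\big),\qquad Y_i=\delta_j^{-E^{k+3-i}}\quad(1\le i\le k+2).$$
Let $\Lambda_i$ be the set of integer points in the linear span of
$$\{m\in\Z^k:|m|\le Y_i,\ \|m\xi\|\le1/R_{n_j+iK}\}.$$
These lattices decrease with $i$, so $\Lambda_i=\Lambda_{i+1}$ for some $i\le k+1$. Fix such an $i$, and put
$$\Lambda=\Lambda_i,\qquad Y=Y_{i+1},\qquad n_{j+1}=n_j+iK+7.$$
Note that $Y\ge\delta_{j+1}^{-3}$ and $Y=R_n^{o(1)}$. Let $G$ and $\mu_M$ be associated with $\Lambda$ as before.

Choose a maximal independent family among the vectors defining $\Lambda_{i+1}$. It spans a sublattice of $\Lambda$ of index $q_*\le k!\,Y^k$. By Cramer's rule there is a real matrix $\xi^0$ such that $m\xi^0\in\Z^2$ for all $m$ in this family, and
$$|\xi-\xi^0|=O(Y^k/R_{n_j+(i+1)K}).$$
Then $q_*m\xi^0\in\Z^2$ for all $m\in\Lambda$. By \eqref{eq:norm} and the choice of $K$,
\begin{equation}\label{eq:model}
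|\xi g-\xi^0g|\le R_n^{-1}
\end{equation}
throughout the stage. Moreover
\begin{equation}\label{eq:nonres}
\|m\xi^0\|\ge\frac1{2R_{n_j+iK}}\qquad\text{if }m\notin\Lambda,\ |m|\le Y^E.
\end{equation}

\emph{Step 3: the level.} Put $c=(88k)^{-k-1}$ and $H_t=\lfloor\delta_j^{-c}\rfloor^{(88k)^t}$ for $0\le t\le k+1$. Let $S_t$ be the linear span of those $m\in\Lambda$ for which $|m|$ and the order of $m\xi^0$ in $(\Q/\Z)^2$ are both at most $H_t$. These spaces increase with $t$, so $S_t=S_{t+1}$ for some $t\le k$. Put $H=H_t$.

Some positive integer $\ell'\le k!\,H^{2k}$ satisfies $\ell'm\xi^0\in\Z^2$ for all $m\in S_t\cap\Z^k$. Put
$$\ell=\ell_j=N|D_j|\ell'\le H^{2k+2}\le\delta_j^{-1}.$$
If $m\in\Lambda\setminus S_t$ and $|m|\le H^3$, then $m\xi^0$ has order greater than $H^{88k}$. So every $m\in\Lambda$ with $|m|\le H^3$ is major or minor for $\xi^0$, in the sense of Lemma~\ref{lem:six}.

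Steps 2 and 3 do not involve the choices $b_n$. We carry them out for all $j$ in advance, and then put
$$W=\ell_{j+1}^2|D_jD_{j+1}|\le Y,\qquad q=q_*\ell_jW\le Y^{k+3}.$$
The induction hypothesis, at the start of stage $j$, is that $g$ is integral and
\begin{equation}\label{eq:induction}
g\equiv I\pmod{\ell_j^2},\qquad\|\xi_jg-\xi_j\|\le\delta_j.
\end{equation}
It holds for $j=j_0$, where $g=I$. All twisting numbers $a$ in the stage will be multiples of $\ell$, so $g$ remains in $\Gamma_\ell$.

\emph{Step 4: the first $iK+1$ twists.} Number the steps of the stage by $t=n-n_j+1$. Let $x_t\in\TT$ be the column of $\xi^0g$ created at step $t$. It is the pivot for step $t+1$. Put
$$M_t=Y^{(8k+10)(k+3)^{K_1-t}},\qquad\text{so that }M_{t-1}=M_t^{k+3}\text{ and }M_0\le Y^E.$$
Let $t\ge2$, and let $a$ run over an arithmetic progression with difference $\ell$ or $q$ and with $R_n^{1+o(1)}$ terms. Apply Lemma~\ref{lem:vino}, with $\sigma=M_t^{-k-1}$, to each $m\notin\Lambda$ with $|m|\le M_t$. Nonzero multiples of $m$ are also outside $\Lambda$. So, except for a proportion $3^k/M_t$ of the values of $a$,
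\begin{equation}\label{eq:amplify}
\mu_{M_t}(x_t)\ge\min\big(M_t^{-k-2},\ R_n^{1+o(1)}\mu_{M_{t-1}}(x_{t-1})\big).
\end{equation}

For $t=1$, let $x$ be the pivot and $y$ the other column of $\xi^0g$. By \eqref{eq:norm} and \eqref{eq:nonres}, each $m\notin\Lambda$ with $|m|\le M_0$ satisfies
$$\max(\|m\cdot x\|,\|m\cdot y\|)\ge\lambda:=\big(4R_{n_j+iK}R_{n_j}^{2/\epsilon}\big)^{-1}.$$
Take $m\notin\Lambda$ with $|m|\le M_1$. Suppose first that $\|l\ell\,m\cdot x\|<\lambda/(4R_n)$ for some $1\le l\le2M_1^{k+1}$. Then $\|l\ell\,m\cdot y\|\ge\lambda$, and so $\|m\cdot(y+ax)\|\ge\lambda/(2l\ell)$ for all $|a|\le R_n$. If there is no such $l$, Lemma~\ref{lem:vino} applies with $\lambda/(4R_n)$ in place of $\lambda$. Thus, except for a proportion $3^k/M_1$ of the multiples $a$ of $\ell$ in $[0,R_n]$,
\begin{equation}\label{eq:first}
\mu_{M_1}(x_1)\ge\lambda R_n^{-o(1)}.
\end{equation}

At each step $t\le iK+1$, consider the multiples $a$ of $\ell$ in $[0,R_n]$ that change $\xi^0g$ by at most $\delta_j$ modulo integers. By the pigeonhole principle they form a proportion at least $(\delta_j/2)^k$. Discard the smaller half of them, and those that violate \eqref{eq:first} or \eqref{eq:amplify}. The remaining values are admissible. There are $R_n^{1+o(1)}$ of them, each of size $R_n^{1+o(1)}$.

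Write $n=n_j+iK$. We have $R_nR_{n-1}\ge R_n^{3/2}$, while $1/\lambda\le4R_n^{7/5}$ by the choice of $K$. So iterating \eqref{eq:amplify} gives
\begin{equation}\label{eq:generic}
\mu_{M_t}(x_t)\ge M_t^{-k-2}
\end{equation}
for $t=iK+1$. At this point $\|\xi^0g-\xi^0\|=O(\delta_j)$, which is at most $1/H$.

\emph{Step 5: the last six twists.} Since $q$ is at most a fixed power of $H$, Lemma~\ref{lem:six} applies to $\xi^0$ and $g$. It prescribes the last six twisting numbers modulo $q$. We lift them to integers one at a time, keeping \eqref{eq:generic}.

Suppose the twist changes column $\nu\in\{1,2\}$ of $g$ from $v$ to $v+av'$. As $a$ runs over the prescribed class modulo $q$, the point
$$\xi^0(v+av')/W\in\TT$$
moves in one coset of $G$, in increments of $\zeta=(q/W)\xi^0v'\in G$. We select a target $z$ in this coset.

For the first four twists, choose $z$ so that $Wz$ is within $2/H$ of $\xi^0e_\nu$. This is possible by Lemma~\ref{lem:six}, since $G$ is divisible. For the last two twists the new column is congruent to $e_\nu$ modulo $q$, and we take $z=\xi^0e_\nu/W$.

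By \eqref{eq:generic} for the pivot, $\mu_{Y^6}(\zeta)\ge R_n^{-o(1)}$. Apply Lemma~\ref{lem:equi} with $Y^2$ in place of $H$. Among the $a\in[R_n/2,R_n]$ in the prescribed class, a proportion at least $Y^{-8k}$ bring the point within $Y^{-2}$ of $z$. The proportion violating \eqref{eq:amplify} is at most $3^k/M_t$, which is much smaller. The remaining values are admissible, and they satisfy \eqref{eq:generic}. This proves (d).

\emph{Step 6: conclusion.} By \eqref{eq:model}, every matrix $g$ in the stage satisfies $\|\xi g-\xi\|\le4/H$. The columns of $\xi g-\xi$ are
$$\frac{\big(\det(u,h^{-1}p_i-p_i)\big)_i}{ND_j},\qquad u=u_j,\ u_{j+1}.$$
So $h^{-1}p_i$ is within $O\big((|u_j|+|u_{j+1}|)/H\big)$ of $p_i+\Z^2$. Step $n$ changes one column by $\pm(b_n/N)\big(\det(w_n,h_{n-1}^{-1}p_i)\big)_i$, which must therefore be within $8/H$ of $\Z^k$. Also $b_n=\pm a/D_j\in N\Z$. Thus (a), (b) and (c) hold with $\eta_n=H^{-1/2}$.

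At the end of the stage $g\equiv I\pmod W$ and $\|\xi(g-I)/W\|\le2Y^{-2}$. In the coordinates of the next stage, $h$ is described by a matrix $g'$ with
$$g'-I=P_{j+1}^{-1}P_j(g-I)P_j^{-1}P_{j+1},$$
$$\xi_{j+1}(g'-I)=\xi_j(g-I)\adj(P_j)P_{j+1}/D_{j+1}.$$
By the definition of $W$, the first matrix is divisible by $\ell_{j+1}^2$. The second is within $O(|P_j||P_{j+1}|/Y)$ of an integer matrix, and this error is at most $\delta_{j+1}$. This is \eqref{eq:induction} for $j+1$.
\end{proof}

\subsection{Dimension of the limit set}
For an admissible sequence put
$$\mathbf v_n=h_{n-1}w_n=h_nw_n,\qquad d_n=\det(w_n,w_{n+1})\neq0.$$
Then
$$\mathbf v_{n+1}=b_nd_n\mathbf v_n+h_{n-1}w_{n+1}.$$
After the first step, $w_{n+1}$ is a combination of $w_{n-1}$ and $w_n$ with coefficients at most $R_n^{o(1)}$. So $h_{n-1}w_{n+1}$ is the same combination of $\mathbf v_{n-1}$ and $\mathbf v_n$. By induction,
$$|\mathbf v_{n+1}|=R_n^{1+o(1)}|\mathbf v_n|.$$
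Hence, as $n\to\infty$, $\log|\mathbf v_n|=(1+o(1))\epsilon^{-1}\log R_n$.

Since $\det(\mathbf v_n,\mathbf v_{n+1})=d_n$, the lines through $\mathbf v_n$ and $\mathbf v_{n+1}$ make an angle $R_n^{-1+o(1)}|\mathbf v_n|^{-2}$. Two different choices of $b_n$ give vectors $\mathbf v_{n+1}$ whose determinant is a nonzero integer. Their lines therefore make an angle at least $R_n^{-2+o(1)}|\mathbf v_n|^{-2}$.

It follows that the arcs of radius $R_n^{-1/2}|\mathbf v_n|^{-2}$ about the directions $\mathbf v_n$ are nested along each branch of the tree. Each contains $R_n^{1+o(1)}$ arcs of the next level, separated by gaps of size at least $R_n^{-2+o(1)}|\mathbf v_n|^{-2}$. So along each branch the directions $\mathbf v_n$ converge. By \eqref{eq:falconer}, the set of limits has dimension at least
$$\frac{1/\epsilon}{2/\epsilon+1}=\frac1{2+\epsilon}.$$

\subsection{The limit directions have $s$ pieces}
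Fix an admissible sequence, with limit direction $\theta$. Let $\Omega_n$ be the complement in $T$ of the discs of radius $3\eta_n|w_n|$ about the $p_i$. By (c) these discs are embedded and disjoint.

We construct isomorphisms of covers $\iota_n:X_{h_n}\to X$ over $\Omega_n$, starting from the identity. By (b), $\iota_{n-1}$ extends or restricts to an isomorphism over $\Omega_n$, since the annuli involved contain no branch points. By (a) and the remark after Lemma~\ref{lem:twist}, there is an isomorphism $X_{h_n}\to X_{h_{n-1}}$ over $\Omega_n$ that keeps each point on its closed leaf in direction $w_n$. Let $\iota_n$ be this isomorphism followed by $\iota_{n-1}$.

Let $Z_n\subset X$ be the union of the closed leaves in direction $w_n$ that lie over $\Omega_n$. Then $|X\setminus Z_n|=O(\eta_n|w_n|^2)$. Let $C_n^l$ be $B_j^l$ or $B_{j+1}^l$, according as $w_n$ is $u_j$ or $u_{j+1}$ in stage $j$. Define
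$$E_n^l=\iota_{n-1}^{-1}(C_n^l\cap Z_n)=\iota_n^{-1}(C_n^l\cap Z_n).$$
The two expressions agree because $C_n^l\cap Z_n$ is a union of closed leaves. As a subset of $X$, the set $E_n^l$ is $\mathbf v_n$-invariant.

Both $E_n^l$ and $E_{n+1}^l$ are preimages under the area preserving map $\iota_n$. So, for $n$ in stage $j$,
$$|E_n^l\sd E_{n+1}^l|\le|B_j^l\sd B_{j+1}^l|+|X\setminus Z_n|+|X\setminus Z_{n+1}|.$$
The stages have bounded length, so these numbers are summable. Thus $E_n^l$ converges in measure to a set $E^l$. The areas of the $E^l$ and of their pairwise intersections are the limits of those of the $B_j^l$. Hence the $E^l$ are disjoint and have positive area.

For fixed time, the unit speed flows in the directions $\pm\mathbf v_n$ converge almost everywhere, and hence strongly on $L^1$, to the flow in direction $\theta$. Therefore each $E^l$ is invariant in direction $\theta$.

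All but countably many of the limit directions are minimal, so $\Hdim\NE_s(X)\ge1/(2+\epsilon)$. Letting $\epsilon\to0$ and using Masur's upper bound gives (4). This finishes the proof of Theorem~\ref{thm:general}, and with it that of Theorem~\ref{thm:main}. \qed

\section{Proof of Theorem~\ref{thm:algebraic}}

Take the $p_i$ algebraic, and suppose that some irrational direction has $s$ pieces $A^1,\dots,A^s$. We construct a tame splitting sequence of order $s$. By Theorem~\ref{thm:general} this gives $\Hdim\NE_s(X)=1/2$.

Translate so that $p_1=0$. Let $\Theta v=(\det(v,p_i))_i$ as before, and put
$$\Lambda=\Big\{m\in\Z^k:\sum m_ip_i\in\Q^2\Big\}.$$
This lattice is primitive. Let $G$ be the associated subtorus and $\mathfrak g=\Lambda^\perp\subset\R^k$. Choose a positive integer $q_*$ with $q_*\Theta\Z^2\subset G$ modulo $\Z^k$. There is a constant $C$ such that, for long primitive vectors $v$,
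\begin{equation}\label{eq:liouville}
\mu_{|v|/C}(\Theta v)\ge|v|^{-C}.
\end{equation}
To see this, let $m\notin\Lambda$, and expand $\sum m_ip_i$ in a basis, containing $1$, of the number field generated by the coordinates. Some basis element other than $1$ has a nonzero coefficient in $\Q^2$. This coefficient has size $O(|m|)$ and bounded denominator. If $m\cdot\Theta v$ is rational, then $v$ is parallel to it, so $|v|=O(|m|)$. Otherwise Liouville's inequality gives $\|m\cdot\Theta v\|\ge(2|m||v|)^{-O(1)}$.

We first find covers in the orbit of $X$ that nearly split in both coordinate directions. Apply Lemma~\ref{lem:towers} with $n=\lfloor m/2\rfloor$, $n'=2m$, and $L$ tending slowly to infinity. This gives $v_m$-invariant sets converging to each $A^l$. Let $h\in\SL(2,\Z)$ have columns $v_{m+1}$ and $\pm v_m$. On $X_h$ we then have, for each $l$, a horizontally invariant set $B^l$ and a vertically invariant set $\tilde B^l$. Both converge to $A^l$ as $m\to\infty$.

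The horizontal and vertical circles through the marked points cut $X_h$ into rectangles. Suppose $B^l$ and $\tilde B^l$ have densities $\beta$ and $\tilde\beta$ in one rectangle. Their symmetric difference then has density
$$\beta(1-\tilde\beta)+\tilde\beta(1-\beta)\ge\min(\beta,1-\beta).$$
The number $\beta$ is the same for all rectangles of a horizontal cylinder. Rounding it to $0$ or $1$, and doing the same for $\tilde\beta$, we may assume that all these sets are unions of rectangles.

Let $x,y\in[0,1)^k$ be the vectors of horizontal and vertical coordinates of the marked points of $X_h$. Define the \emph{type} of the configuration to consist of:
\begin{itemize}
\item the affine spaces $x+\mathfrak g$ and $y+\mathfrak g$;
\item the order relations among the $x_i$ and among the $y_i$;
\item the gluing pattern of the rectangles;
\item the lists of rectangles in the sets $B^l$ and $\tilde B^l$.
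\end{itemize}
There are finitely many types. Pass to a subsequence on which the type is constant and $(x,y)$ converges to some $(x_\infty,y_\infty)$.

For large $m$, \eqref{eq:liouville} shows that $x_i=x_{i'}$ or $y_i=y_{i'}$ can hold only if the difference of the $i$th and $i'$th basis vectors lies in $\Lambda$. So the possible coordinates for this type form a product $\CCC\times\CCC'$ of convex sets, open in $x+\mathfrak g$ and $y+\mathfrak g$ respectively.

The areas of the sets $B^l,\tilde B^l$ and of their intersections are polynomials in $(x,y)$. At $(x_\infty,y_\infty)$ these polynomials give $|B^l\sd\tilde B^l|=0$, $|B^l|=|A^l|$, and $|B^l\cap B^{l'}|=0$ for $l\ne l'$. Fix $x_*\in\CCC$ and put
$$x(j)=x_\infty+2^{-j}(x_*-x_\infty).$$
By convexity, $\CCC$ contains a relative ball of radius $c2^{-j}$ about $x(j)$, with $c>0$ independent of $j$. Define $y(j)\in\CCC'$ in the same way.

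Start from a member $X_h$ of the subsequence with $m$ large. We apply horizontal twists at odd steps $j$ and vertical twists at even steps, and describe the horizontal case. Let $u_j=he_1$. By induction it is at least as long as $he_2$, and $y\equiv\Theta u_j$.

Apply Lemma~\ref{lem:equi} to $\zeta=q_*\Theta u_j$ and $z=(x-x(j))/N$, with $H$ a large constant times $2^j$. Provided $q_*H^3\le|u_j|/C$, inequality \eqref{eq:liouville} yields an integer $b\in Nq_*\Z$ with
$$|u_j|^{C'}\le b\le2Nq_*|u_j|^{C'},\qquad by\equiv x-x'\pmod{N\Z^k}.$$
Here $C'\ge2$ is a constant, and $x'\in x+\mathfrak g$ is within $c2^{-j}$ of $x(j)$.

Lemma~\ref{lem:twist} applies with $c_i=x_i-x_i'$. It shows that $X_{hU(b)}$ is obtained from $X_h$ by dragging the marked points from $(x,y)$ to $(x',y)$. This path stays in $\CCC\times\CCC'$, so the new cover has the same type. Its sets $B^l$ are unchanged as subsets of $X$, because $\psi$ preserves closed horizontal leaves. Call them $B_j^l$, and replace $h$ by $hU(b)$.

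The next vector $u_{j+1}$ is the new second column of $h$. It satisfies
$$|u_j|^2\le|u_{j+1}|\le|u_j|^{C'+2}.$$
In particular the condition $q_*H^3\le|u_j|/C$ holds at every step if $m$ was chosen large enough.

After step $j\ge2$ the coordinates are within $O(2^{-j})$ of $(x_\infty,y_\infty)$. Hence $|B_j^l\sd B_{j+1}^l|=O(2^{-j})$, and the limit sets are disjoint with areas $|A^l|$. This is a tame splitting sequence of order $s$, and the proof of Theorem~\ref{thm:algebraic} is complete. \qed

\end{document}
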